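\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\parskip \medskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\gh}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\pcap}{\mathrm{pCap}}
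\newcommand{\ccap}{\mathrm{Cap}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}

\begin{document}

\title{\bf Crossing probabilities in high dimensional critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the probability that two macroscopic sets are not connected in high dimensional critical percolation. For disjoint compact sets $A,B\subset\R^d$ satisfying a mild regularity condition, the sets $nA$ and $nB$ are disconnected with probability
$\exp(-(\kappa+o(1))\,\ccap(A,B)\,n^{d-6})$. Only the constant $\kappa$ depends on the lattice. The functional $\ccap(A,B)$ is given by the unique solution of a system of two semilinear elliptic equations with boundary blow-up, and it satisfies a variational principle. This is a counterpart of Cardy's formula above six dimensions, and it carries the theory of p-capacity into the regime where crossing clusters proliferate. The proof shows that conditioning on disconnection tilts the law of a cluster by a linear functional of its occupation measure, and identifies this functional by an exact sum rule.

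\bigskip
\noindent MSC 2020 \emph{subject classifications.} Primary 60K35, Secondary 60F10, 31B15.
\end{abstract}

\section{Introduction}

The purpose of this paper is to determine crossing probabilities for critical percolation above the upper critical dimension. We work on $\Z^d$ with $d>6$. Two distinct sites are neighbours when their $\ell^1$ distance is at most $L$, and edges are open independently with the critical probability $p=p_c$. We write $\P$ for the law of the configuration, $\cC(x)$ for the cluster of $x$, and $\tau(x,y)=\tau(y-x)=\P(x\con y)$ for the two point function. We assume throughout that either $d$ or $L$ is large enough for the results of~\cite{BRH} to apply. This covers sufficiently spread-out models in every dimension $d>6$, and the assumption enters only through Theorems~\ref{thm.known}--\ref{thm.iic} below. In particular $\tau(x)$ is asymptotic to a multiple of $\|x\|^{2-d}$, see~\cite{HvdHS,Hara,FvdH}.

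Asselah, Schapira and Sousi~\cite{ASS} introduced the p-capacity of a finite set, $\pcap(A)=\lim_{\|z\|\to\infty}\P(z\con A)/\tau(z)$, and proved that for fixed finite sets $A$ and $B$,
\begin{equation}\label{eq.dilute}
\P(A\con z+B)\sim \pcap(A)\,\pcap(B)\,\tau(z),\qquad\text{as }\|z\|\to\infty.
\end{equation}
Their conjecture that $\pcap$ is comparable to the Bessel--Riesz capacity of index $d-4$ was proved by Schapira~\cite{Sch}. It is also now known that a large critical cluster converges to super-Brownian motion, by work of Blanc-Renaudie and Hutchcroft~\cite{BRH}, and independently of Chatterjee, Chinmay, Hanson and Sosoe~\cite{CCHS26} and Cabezas, Croydon, Fribergh and Kawamoto~\cite{CCFK}.

These results describe one cluster, or a bounded number of them. The classical crossing problem is of another kind. If $A$ and $B$ are balls of radius $n$ at distance of order $n$, then the right hand side of~\eqref{eq.dilute} is of order $n^{d-6}$. This reflects Aizenman's discovery~\cite{A97} that spanning clusters proliferate when $d>6$, so that crossing probabilities tend to one. The geometry of $A$ and $B$, which in the plane is recorded by Cardy's formula~\cite{Cardy,Smirnov}, then shows up in the probability that no cluster crosses. We therefore set, for disjoint finite $A,B\subset\Z^d$,
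\[
\pcap(A,B)=-\log\P(A\ncon B).
\]
In view of~\eqref{eq.dilute}, this is the p-capacity of the condenser $(A,B)$. Our main result gives its scaling limit.

Call a non-empty compact set $A\subset\R^d$ \emph{regular} if there is $c>0$ such that for all $x\in A$ and $\eps\in(0,1]$, the set $\{y\in A:\|y-x\|\le\eps\}$ contains a Euclidean ball of radius $c\eps$. The closure of a bounded Lipschitz domain is regular. Write $d_A$ for the distance to $A$, and $A_n=nA\cap\Z^d$. Given disjoint regular sets $A$ and $B$, we consider on $\Omega=\R^d\setminus(A\cup B)$ the system
\begin{equation}\label{eq.hard}
\Delta u=\tfrac12u^2+uv,\qquad \Delta v=\tfrac12v^2+uv,
\end{equation}
with the boundary conditions
\begin{equation}\label{eq.bc}
\liminf_{x\to A}d_A^2u>0,\quad \lim_{x\to A}v=0,\qquad
\liminf_{x\to B}d_B^2v>0,\quad \lim_{x\to B}u=0,\qquad
\lim_{x\to\infty}(u+v)=0.
\end{equation}

\begin{theorem}\label{thm.main}
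There exists $\kappa=\kappa(d,L)>0$ such that the following holds. For any disjoint regular sets $A,B\subset\R^d$, the problem~\eqref{eq.hard}--\eqref{eq.bc} has a unique non-negative classical solution $(u,v)$, the number
\[
\ccap(A,B)=\frac12\int_\Omega u^2v=\frac12\int_\Omega uv^2
\]
is positive and finite, and
\[
\lim_{n\to\infty}\frac{1}{n^{d-6}}\log\P(A_n\ncon B_n)=-\kappa\cdot\ccap(A,B).
\]
\end{theorem}

The functional $\ccap$ does not depend on $L$. It is invariant under all Euclidean isometries and homogeneous of degree $d-6$. The constant is $\kappa=(2d\,\mathsf A)^{-3}\,\mathsf V^{-2}$, where $\mathsf A$ and $\mathsf V$ are the amplitude and the vertex factor of~\cite{BRH}. Taking for $A$ a ball or a cube, and for $B$ a shell around it, gives the exponential rate of the probability that an annulus is not crossed. To our knowledge even the existence of this rate is new.

The question of a variational formula for the p-capacity was raised in~\cite{ASS}. Our second result gives one for the scaling limit of the condenser capacity. Let $\br x=1+\|x\|$ and $\varphi(x)=\br x^{4-2d}$. Let $\cP$ be the set of continuous functions $u$ on $\R^d$ such that, for some $C$, one has $|u(x)|\le C\br x^{2-d}$, and $|\Delta u|\le C\varphi$ in the sense of distributions.

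\begin{theorem}\label{thm.var}
For any disjoint regular sets $A$ and $B$,
\[
\ccap(A,B)=\sup\int_{\R^d}\big(\nabla u\cdot\nabla v+uv(u+v)\big),
\]
where the supremum is over non-negative $u,v\in\cP$ such that $\Delta u\ge\frac12u^2+uv$ outside $A$, and $\Delta v\ge\frac12v^2+uv$ outside $B$.
\end{theorem}

Both theorems are deduced from a result on ghost fields, which also explains the meaning of $u$ and $v$. Given $h_1,h_2:\Z^d\to[0,\infty]$, add two vertices $\gh_1,\gh_2$ to the graph, and join each $x\in\Z^d$ to $\gh_i$ by an edge which is open with probability $1-e^{-h_i(x)}$, independently of everything else. The word cluster always refers to lattice edges only. Let $S_i$ be the union of the clusters which are joined to $\gh_i$ by an open edge. Then $\gh_1\ncon\gh_2$ if and only if $S_1\cap S_2=\emptyset$, and we write
\[
Z=\P(\gh_1\ncon\gh_2)\qquad\text{and}\qquad\mu=\P(\,\cdot\mid\gh_1\ncon\gh_2).
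\]
A \emph{field} is an almost everywhere continuous function $f$ on $\R^d$, with $0\le f\le C\varphi$ for some $C$. Set $\alpha=2d\,\mathsf A\mathsf V$ and $\vartheta=(2d\,\mathsf A)^2\mathsf V$, so that $\kappa=1/(\alpha\vartheta)$.

\begin{theorem}\label{thm.ghost}
Let $f_1,f_2$ be fields, and let $h_i(x)=f_i(x/n)/(\vartheta n^4)$. The system
\begin{equation}\label{eq.soft}
-\Delta u+\tfrac12u^2+uv=f_1,\qquad-\Delta v+\tfrac12v^2+uv=f_2
\end{equation}
has a unique solution with $u,v\in\cP$ non-negative. Moreover,
\[
\lim_{n\to\infty}\frac{-\log Z}{\kappa n^{d-6}}=\cE(f_1,f_2):=\int_{\R^d}\big(\nabla u\cdot\nabla v+uv(u+v)\big),
\]
and for every $x\in\R^d$,
\begin{equation}\label{eq.profile}
\lim_{n\to\infty}\alpha n^2\mu(\lfloor nx\rfloor\in S_1)=u(x),\qquad
\lim_{n\to\infty}\alpha n^2\mu(\lfloor nx\rfloor\in S_2)=v(x).
\end{equation}
\end{theorem}

\begin{remark}
In the physics literature percolation is described by the $q\to1$ limit of a cubic Landau--Ginzburg theory for the Potts model, see e.g.~\cite{PL}. The system~\eqref{eq.soft} is the formal saddle point equation of this theory with two distinguished colours, and Theorem~\ref{thm.ghost} shows that the saddle point gives the exact exponential rate. For sign clusters of the Gaussian free field on metric graphs, Lupu and Werner~\cite{LW} found an exact formula for disconnection probabilities, in which the role of $\ccap$ is played by an effective conductance. Here no such formula is available, and the equations are nonlinear.
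\end{remark}

All our results are at $p=p_c$ and concern connections in the whole lattice. Domains with a free boundary and near-critical parameters are not treated.

\textbf{Organisation}: Section~\ref{sec.prelim} states the results that we import and outlines the argument. Section~\ref{sec.pde} studies the system~\eqref{eq.soft}. In Section~\ref{sec.edges} we prove a decorrelation estimate under $\mu$, and in Section~\ref{sec.cluster} we use it to compute the effect on $Z$ of deleting a cluster. Theorem~\ref{thm.ghost} is proved in Section~\ref{sec.ghost}, and Theorems~\ref{thm.main} and~\ref{thm.var} in Section~\ref{sec.sets}.

\textbf{Notation}: We write $f\lesssim g$ when $f\le Cg$ for a constant $C$, and $f\asymp g$ when also $g\lesssim f$. We let $Q(x,r)=\{y\in\Z^d:\|y-x\|_\infty\le r\}$ and $h(K)=\sum_{x\in K}h(x)$. A connection \emph{off} a set of vertices is one which avoids this set. We denote by $G=(-\Delta)^{-1}$ the Green operator of $\R^d$, and by $A^\eps$ the closed $\eps$-neighbourhood of $A$.

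\section{Preliminaries and overview}\label{sec.prelim}

We use the Harris and BK inequalities freely, see~\cite{Gri}. The first imported result gathers standard bounds. In order, they can be found in~\cite{HvdHS,Hara}, in~\cite{BA,BRH}, in~\cite{KN} and in~\cite{CH}.

\begin{theorem}\label{thm.known}
One has $\tau(x)\asymp\br x^{2-d}$, and for $r\ge1$,
\[
\P(|\cC(0)|\ge r)\lesssim r^{-1/2},\qquad
\P(0\con Q(0,r)^c)\lesssim r^{-2},\qquad
\P\big(0\con Q(0,r)^c\text{ inside }\{x_1\ge0\}\big)\lesssim r^{-3}.
\]
\end{theorem}

Write $\tau_j$ for the $j$-th convolution power of $\tau$. Since $d>6$, for $j\in\{1,2,3\}$ and $r\ge1$,
\begin{equation}\label{eq.conv}
\tau_j(x)\lesssim\br x^{2j-d},\qquad \sup_{x}\sum_{y\in Q(0,r)}\tau_j(x,y)\lesssim r^{2j},\qquad \tau_2(x)^2\lesssim\tau(x).
\end{equation}

Let $X$ be the total occupation measure of super-Brownian motion under its canonical measure $\N_x$, see~\cite{LG}. We choose the normalisation for which, given a bounded measurable $f\ge0$, the bounded function $U(x)=\N_x[1-e^{-X(f)}]$ satisfies
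\begin{equation}\label{eq.laplace}
-\Delta U+\tfrac12U^2=f
\end{equation}
in the sense of distributions. Then $\N_x[X(f)]=Gf(x)$, and $\N_x(X(1)>s)$ is a multiple of $s^{-1/2}$. For $K\subset\Z^d$, let
\[
X_n^K=\frac1{\vartheta n^4}\sum_{y\in K}\delta_{y/n}.
\]
In this normalisation the main results of~\cite{BRH} give the following.

\begin{theorem}[{\cite[Theorems 1.4 and 1.6]{BRH}}]\label{thm.sbm}
Let $x\in\R^d$ and $K=\cC(\lfloor nx\rfloor)$. If $H$ is a bounded weakly continuous function of a finite measure, which vanishes when the total mass is small enough, then $\alpha n^2\,\E[H(X_n^K)]\to\N_x[H(X)]$. Moreover, if $x,y,z$ are distinct, then $n^{2d-6}\,\P(\lfloor ny\rfloor,\lfloor nz\rfloor\in K)$ converges.
\end{theorem}

We also need the robust construction of the incipient infinite cluster.

\begin{theorem}[\cite{CCHS25}]\label{thm.iic}
There is a probability measure $\nu$ such that for every event $E$ depending on finitely many edges,
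\[
\lim_{k\to\infty}\ \sup_{V,W}\big|\P(E\mid0\con V\text{ off }W)-\nu(E)\big|=0,
\]
the supremum being over all $V,W\subset\Z^d\setminus Q(0,k)$ for which the conditioning event has positive probability.
\end{theorem}

We now list some properties of the conditioned measure. We always have $\sum_x\min(1,h_i(x))<\infty$, so $S_1$ and $S_2$ are finite. For a finite set $D$ of lattice edges, let $Z_D$ and $\mu_D$ be defined as $Z$ and $\mu$, but on the graph with $D$ deleted. The following facts hold on this graph, and also with the indices $1$ and $2$ exchanged.
\begin{enumerate}
\item[(P1)] One has $Z_D=\E[e^{-h_2(S_1)}]$, and the law of $S_1$ under $\mu_D$ is its unconditioned law tilted by $e^{-h_2(S_1)}$. In particular $-\log Z_D$ is concave in $h_2$.
\item[(P2)] Under $\mu_D$ and given $S_2$, the edges which do not touch $S_2\cup\{\gh_2\}$ are independent and have their original probabilities. The same holds for the lattice edges which do not touch $S_1\cup S_2$, given both sets. In particular, given $S_2$, the set $S_1$ is stochastically dominated by its unconditioned version.
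\item[(P3)] Under $\mu_D$, increasing square integrable functions of $S_1$ are positively correlated.
\end{enumerate}
The first two follow by conditioning on the open component of a ghost vertex. The third is the theorem of van den Berg, H\"aggstr\"om and Kahn~\cite{BHK}, which says that the component of a vertex is positively associated when conditioned to avoid another vertex. It passes from finite graphs to ours because $S_1$ and $S_2$ are finite. We use it through an observation of Newman~\cite{New}: if $F\pm f$ and $F'\pm f'$ are all increasing functions of the same set $S_i$, then
\begin{equation}\label{eq.newman}
|\Cov_{\mu_D}(f,f')|\le\Cov_{\mu_D}(F,F').
\end{equation}
Indeed, it suffices to add the inequalities $\Cov(F+f,F'\mp f')\ge0$ and $\Cov(F-f,F'\pm f')\ge0$.

\textbf{Overview:} For a finite set of sites $K$, let $Z^K$ be the probability that $\gh_1\ncon\gh_2$ when the sites of $K$ are deleted, and let $\Psi(K)=\log(Z^K/Z)$. Fix a site $o$. For non-empty $I\subseteq\{1,2\}$, write $h_I=\sum_{i\in I}h_i$ and $S_I=\bigcup_{i\in I}S_i$. Conditioning on the cluster of $o$ gives
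\begin{equation}\label{eq.cavity}
\mu\big(\cC(o)=K,\ o\notin S_I\big)=\P(\cC(o)=K)\,e^{\Psi(K)-h_I(K)},
\end{equation}
and hence
\begin{equation}\label{eq.cavity2}
\mu(o\in S_I)=\E\big[1-e^{\Psi(\cC(o))-h_I(\cC(o))}\big].
\end{equation}
If the clusters formed a Poisson cloud, $\Psi$ would vanish. In fact it is of order one for a macroscopic cluster, and it carries all the interaction between this cluster and the others.

The heart of the proof is that $\Psi$ is asymptotically linear: $\Psi(K)\approx X_n^K(g)$ for some bounded deterministic function $g$. Each edge touching $K$ contributes to $\Psi(K)$ through the probability, of order $n^{-4}$, that it joins $S_1$ to $S_2$. Convexity and positive association show that this probability hardly depends on the distant parts of $K$. Theorem~\ref{thm.iic} then gives a law of large numbers along $K$.

We never compute $g$ from its microscopic definition. By~\eqref{eq.cavity2}, Theorem~\ref{thm.sbm} and~\eqref{eq.laplace}, the limit $U_I$ of $\alpha n^2\mu(\lfloor n\cdot\rfloor\in S_I)$ solves $-\Delta U_I+\frac12U_I^2=f_I-g$, with $f_I=\sum_{i\in I}f_i$. Since $S_1$ and $S_2$ are disjoint under $\mu$, we have the sum rule $U_{\{1,2\}}=U_{\{1\}}+U_{\{2\}}$. This forces $g=U_{\{1\}}U_{\{2\}}$, and~\eqref{eq.soft} follows. The scheme is a form of the cavity method. The idea that exact identities can determine the interaction between distinct clusters from the scaling limit of a single one has a precedent in Hutchcroft's work on long-range percolation~\cite{Hut}.

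Finally we pass from ghost fields to sets by counting pioneers, that is, the points where a cluster explored inside a box reaches its boundary. Ghost fields and pioneers were already combined in~\cite{ASS} to bound the p-capacity of a ball.

\section{The limiting equations}\label{sec.pde}

Every $u\in\cP$ equals $G(-\Delta u)$, so it is $C^1$ and $|\nabla u(x)|\lesssim\br x^{1-d}$. This justifies all integrations by parts below.

\begin{lemma}\label{lem.pde}
Let $f_1,f_2$ be fields.
\begin{enumerate}
\item The system~\eqref{eq.soft} has a unique non-negative solution $u,v\in\cP$, and
\begin{equation}\label{eq.energy}
\cE(f_1,f_2)=\int\big(f_1v+\tfrac12u^2v\big)=\int\big(f_2u+\tfrac12uv^2\big).
\end{equation}
\item Along any line segment of pairs of fields, $(u,v)$ is continuous for the uniform norm, and $\cE$ has derivative $\int(\dot f_1v+\dot f_2u)$.
\item Let $\tilde u,\tilde v\in\cP$ be non-negative and solve~\eqref{eq.soft} with right hand sides $\tilde f_1\le f_1$ and $\tilde f_2\le f_2$, of arbitrary sign. Then $\int(\nabla\tilde u\cdot\nabla\tilde v+\tilde u\tilde v(\tilde u+\tilde v))\le\cE(f_1,f_2)$.
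\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof]
Consider the convex set of continuous pairs with $0\le u\le Gf_1$ and $0\le v\le Gf_2$. Map $(u,v)$ to the solutions $u',v'$, vanishing at infinity, of the linear equations
\[
(-\Delta+\tfrac12u+v)u'=f_1,\qquad(-\Delta+\tfrac12v+u)v'=f_2.
\]
By the maximum principle the set is preserved. Also $|\Delta u'|,|\Delta v'|\lesssim\varphi$ uniformly, so the image is relatively compact for the uniform norm. The map is continuous by uniqueness for the linear equations. Schauder's theorem thus gives a solution of~\eqref{eq.soft}. Conversely, every non-negative solution in $\cP$ is a fixed point of this map.

Next let $(u,v)$ be a non-negative solution, and define
\[
\cL_f(u',v')=\int\Big(f_1v'+f_2u'-\nabla u'\cdot\nabla v'-\tfrac12u'v'(u'+v')\Big).
\]
Testing the two equations against $v$ and $u$ respectively shows that $\cL_f(u,v)=\int(\nabla u\cdot\nabla v+uv(u+v))$, and that this equals both integrals in~\eqref{eq.energy}. The equations also say that $(u,v)$ is a critical point of $\cL_f$. Hence, if $z$ is Lipschitz with $|z|\lesssim\br x^{2-d}$ and $|\nabla z|\lesssim\br x^{1-d}$,
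\begin{align*}
\cL_f(u+z,v-z)&=\cL_f(u,v)+\int\big(|\nabla z|^2+\tfrac12(u+v)z^2\big),\\
\cL_f(u+z,v+z)&=\cL_f(u,v)-\int\big(|\nabla z|^2+\tfrac12(3u+3v+2z)z^2\big).
\end{align*}
Use the coordinates $s=u+v$ and $w=u-v$, and write $\cL_f[s,w]=\cL_f(u,v)$. For all $s'\ge0$ and $w'$ in the same class as $z$, we get
\begin{equation}\label{eq.saddle}
\cL_f[s',w]\le\cL_f[s,w]\le\cL_f[s,w'],
\end{equation}
and the inequalities are strict unless $s'=s$, respectively $w'=w$. The sign of $f_1,f_2$ was not used here. If $[s',w']$ is a second solution, then
\[
\cL_f[s,w]\le\cL_f[s,w']\le\cL_f[s',w']\le\cL_f[s',w]\le\cL_f[s,w].
\]
So the two solutions coincide, which proves the first item.

Continuity along a segment follows from compactness and uniqueness. If $[s',w']$ is the solution for other fields $f'$, then~\eqref{eq.saddle} gives
\[
\cE(f')-\cE(f)\ge\cL_{f'}[s,w']-\cL_f[s,w']=\int\Big((f_1'-f_1)\frac{s-w'}2+(f_2'-f_2)\frac{s+w'}2\Big).
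\]
Exchanging $f$ and $f'$ gives a matching upper bound, and the derivative follows by continuity.

For the last item let $\tilde s=\tilde u+\tilde v$ and $\tilde w=\tilde u-\tilde v$, and let $\hat w=\max(-\tilde s,\min(w,\tilde s))$. We claim that
\[
\cL_f[s,w]\ge\cL_f[\max(\tilde s,|w|),w]\ge\cL_{\tilde f}[\tilde s,\hat w]\ge\cL_{\tilde f}[\tilde s,\tilde w].
\]
The outer inequalities are~\eqref{eq.saddle}. For the middle one we compare the integrands. On $\{|w|\le\tilde s\}$ both are evaluated at the same non-negative pair, and $f_i\ge\tilde f_i$. Almost everywhere on $\{w>\tilde s\}$ they equal $f_2w$ and $\tilde f_2\tilde s$ respectively, and $f_2w\ge\tilde f_2\tilde s$. The set $\{w<-\tilde s\}$ is symmetric.
\end{proof}

\section{Deleting edges under the conditioned measure}\label{sec.edges}

From now until the end of Section~\ref{sec.ghost}, $h_1$ and $h_2$ are as in Theorem~\ref{thm.ghost}, and we write
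\[
F_n(f_1,f_2)=\frac{-\log Z}{\kappa n^{d-6}}.
\]
We first work under the following hypothesis, which is removed in Section~\ref{sec.ghost}.
\begin{itemize}
\item[(H)] One has $f_2\gtrsim\varphi$, and $n$ runs along a sequence on which the functions $\theta\mapsto F_n(f_1,\theta f_2)$ converge on $[0,\infty)$ to a function $F$ that is differentiable at $\theta=1$.
\end{itemize}
Fix $M\ge1$ and let $Q_M=Q(0,Mn)$. Implicit constants may depend on the fields and on $M$, and $n$ is always large.

Let $\xi_i(x)=\1(x\in S_i)$ and $b=\tau*(h_1+h_2)$. The decay of $\varphi$ and~\eqref{eq.conv} give
\begin{equation}\label{eq.b}
b(t)\lesssim n^{-2}\br{t/n}^{2-d},\qquad\tau*b\lesssim1,\qquad\tau_2(x,t)\,b(t)\lesssim\tau(x,t)\quad\text{for }x\in Q_M,\ t\in\Z^d.
\end{equation}
For unconditioned percolation on any subgraph, one has $\E[\xi_i(x)]\le b(x)$. If $x,w\in S_i$, then either they have disjoint open paths to $\gh_i$, or there are disjoint open paths from some site $s$ to $x$, to $w$ and to $\gh_i$. So by the Harris and BK inequalities, on any subgraph,
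\begin{equation}\label{eq.cov}
0\le\Cov(\xi_i(x),\xi_i(w))\le\sum_s\tau(x,s)\tau(w,s)b(s)\lesssim n^{-2}\tau_2(x,w).
\end{equation}

Let $\Phi(D)=\log(Z_D/Z)$, and let $J_e$ be the event that the lattice edge $e$ has one endpoint in $S_1$ and the other in $S_2$. For $e\notin D$ we have $Z_D=Z_{D\cup e}(1-p\,\mu_{D\cup e}(J_e))$, and $\mu_{D\cup e}(J_e)\lesssim n^{-4}$ by (P2). Hence, uniformly over all $D$ and $e$,
\begin{equation}\label{eq.first}
0\le\Phi(D\cup e)-\Phi(D)\lesssim n^{-4}.
\end{equation}
The goal of this section is to bound the second differences
\[
\nabla_e\nabla_{e'}\Phi(D)=\Phi(D\cup e\cup e')-\Phi(D\cup e)-\Phi(D\cup e')+\Phi(D).
\]

\begin{proposition}\label{prop.second}
Assume {\rm(H)}. Let $|D|\le Mn^4$, and let $e,e'\notin D$ be distinct edges with endpoints $x\in e$ and $w\in e'$ in $Q_M$. Then
\[
|\nabla_e\nabla_{e'}\Phi(D)|\lesssim n^{-4}\tau(x,w)+n^{-8}.
\]
Moreover, for each $\delta>0$, the left hand side is $o(n^{-8})$, uniformly over such $D,e,e'$ with $\|x-w\|\ge\delta n$.
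\end{proposition}

We need two lemmas on the potentials
\[
Y_i(x)=\sum_z\tau(x,z)\,\xi_i(z).
\]
The first one uses the classical fact that differentiability of a free energy implies concentration, see~\cite{Ellis}. Thanks to (P3), a single direction of differentiability is enough.

\begin{lemma}\label{lem.var}
Under {\rm(H)}, $\Var_{\mu_D}(Y_1(x))\to0$, uniformly over $x\in Q_M$ and $|D|\le Mn^4$.
\end{lemma}

\begin{proof}[\bf Proof]
Let $N=\kappa n^{d-6}$ and $\sigma=h_2(S_1)/N$. By (P1) and~\eqref{eq.first}, for $|\lambda|<1$,
\[
\log\mu_D\big[e^{-\lambda N\sigma}\big]=-N\big(F_n(f_1,(1+\lambda)f_2)-F_n(f_1,f_2)\big)+O(1).
\]
Let $\eps>0$. By (H) and Markov's inequality there is a small $\lambda>0$ such that for all large $n$ and all $a\ge0$,
\[
\mu_D\big(|\sigma-F'(1)|>\eps+a\big)\lesssim e^{-\lambda N(\eps/2+a)}.
\]
Since $N\to\infty$, we get $\Var_{\mu_D}(\sigma)\to0$ uniformly in $D$.

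Now write $Y_1(x)=Y'+Y''$, where $Y'$ is the sum over $\eps n\le\|z-x\|\le n/\eps$. For such $z$ one has $\tau(x,z)\le C_\eps h_2(z)/N$, because $f_2\gtrsim\varphi$. By~\eqref{eq.newman}, $\Var(Y')\le C_\eps^2\,\Var(\sigma)\to0$. For the remainder, (P2), \eqref{eq.b} and~\eqref{eq.cov} give
\[
\mu_D\big[(Y'')^2\big]\le\Big(\sum_{z:\,\|z-x\|\notin[\eps n,n/\eps]}\tau(x,z)b(z)\Big)^2+\sum_s\tau_2(x,s)^2\,b(s)\lesssim\eps^4+n^{-1},
\]
where we used $d\ge7$. Letting $\eps\to0$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem.R}
Let $R_x=\xi_2(x)Y_2(x)$ and fix $\delta>0$. Under {\rm(H)}, $\Cov_{\mu_D}(R_x,R_w)=o(n^{-4})$, uniformly over $|D|\le Mn^4$ and $x,w\in Q_M$ with $\|x-w\|\ge\delta n$.
\end{lemma}

\begin{proof}[\bf Proof]
We begin with a rule for adding a point to a diagram. Consider a bounded number of edge-disjoint open paths, whose probability is bounded using BK by a product of factors $\tau(s,s')$, for a lattice path from $s$ to $s'$, and $b(s)$, for a path from $s$ to $\gh_2$. Require in addition that $z\in S_2$, and sum over $z$ with weight $\tau(x,z)$. We claim that this multiplies the bound by at most a constant.

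To see it, follow an open path from $z$ until it meets $\gh_2$ or one of the given paths. The first case gives an extra factor $\tau*b(x)\lesssim1$. In the second case, recalling that $b=\tau*(h_1+h_2)$, one factor $\tau(s,s')$ is replaced by
\[
\sum_t\tau(s,t)\tau(t,s')\tau_2(t,x)\lesssim\tau(s,s')\big(\tau_3(s,x)+\tau_3(s',x)\big)\lesssim\tau(s,s').
\]
Here we used that $t$ is at distance at least $\|s-s'\|/2$ from $s$ or from $s'$. This proves the rule, which can be iterated.

For a finite set of sites $S$, let $\mathbf P_S$ be percolation on the graph with $D$, $S$ and $\gh_1$ deleted, and let $\bar R_x(S)$ be the expectation of $R_x$ under $\mathbf P_S$. By (P2),
\begin{equation}\label{eq.split}
\Cov_{\mu_D}(R_x,R_w)=\mu_D\big[\Cov_{\mathbf P_{S_1}}(R_x,R_w)\big]+\Cov_{\mu_D}\big(\bar R_x(S_1),\bar R_w(S_1)\big).
\end{equation}

Consider the first term. If the events $\{x,z\in S_2\}$ and $\{w,z'\in S_2\}$ both hold, and no cluster meets both $\{x,z\}$ and $\{w,z'\}$, then they occur disjointly. Hence
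\[
0\le\Cov_{\mathbf P_S}(R_x,R_w)\le\sum_{z,z'}\tau(x,z)\tau(w,z')\,\mathbf P_S\big(x,z,w,z'\in S_2,\text{ a cluster meets both pairs}\big).
\]
We split the last event into three cases.
\begin{itemize}
\item The sites $x$ and $w$ are in the same cluster. We start from three disjoint paths joining a site to $x$, $w$ and $\gh_2$, and add $z$ and $z'$ by the rule. The contribution is $\lesssim n^{-2}\tau_2(x,w)$.
\item They are in different clusters, and $z'\in\cC(x)$, or symmetrically $z\in\cC(w)$. We start from three paths joining a site to $x$, $z'$ and $\gh_2$, together with a path from $w$ to $\gh_2$, and add $z$. After summing over $z'$, the contribution is $\lesssim n^{-4}\tau_3(x,w)$.
\item They are in different clusters, and $z,z'$ both belong to a third one. By~\eqref{eq.b}, the contribution is at most $b(x)b(w)\sum_t\tau_2(x,t)\tau_2(w,t)b(t)\lesssim n^{-4}\tau_3(x,w)$.
\end{itemize}
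As $\|x-w\|\ge\delta n$, the first term of~\eqref{eq.split} is $O(n^{2-d})=o(n^{-4})$.

For the second term we show that for all $S$ and all sites $t$,
\begin{equation}\label{eq.lipR}
0\le\bar R_x(S)-\bar R_x(S\cup t)\lesssim n^{-2}\tau(x,t).
\end{equation}
Suppose that $x$ and $z$ are connected to $\gh_2$, but are not both connected to it off $t$. Take an open path $\gamma$ from $x$ to $\gh_2$, and an open path $\gamma'$ from $z$, stopped when it meets $\gamma$. Then $t$ lies on one of them. If $t\in\gamma$, we start from $\tau(x,t)b(t)$ and add $z$ by the rule. Otherwise $t\in\gamma'$, and $\gamma'$ ends either at $\gh_2$ or at a site $s$ of $\gamma$. After summing over $z$, these two possibilities contribute at most
\[
b(x)\,\tau_2(x,t)\,b(t)+\tau_2(x,t)\sum_s\tau(t,s)\tau(x,s)b(s).
\]
By~\eqref{eq.b} and~\eqref{eq.conv} all these terms are $\lesssim n^{-2}\tau(x,t)$, which proves~\eqref{eq.lipR}.

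It follows that $Cn^{-2}Y_1(x)\pm\bar R_x(S_1)$ are increasing in $S_1$, for some constant $C$. By~\eqref{eq.newman}, Cauchy--Schwarz and Lemma~\ref{lem.var}, the second term of~\eqref{eq.split} is $o(n^{-4})$ as well.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop.second}]
Let $D'=D\cup e\cup e'$ and work under $\mu'=\mu_{D'}$. Let $J^*$ be the event that neither $J_e$ nor $J_{e'}$ holds, but opening both edges connects $\gh_1$ to $\gh_2$. Then
\[
\frac{Z_D}{Z_{D'}}=1-p\mu'(J_e)-p\mu'(J_{e'})+p^2\mu'(J_e\cap J_{e'})-p^2\mu'(J^*),
\]
while $Z_{D\cup e'}/Z_{D'}=1-p\mu'(J_e)$ and $Z_{D\cup e}/Z_{D'}=1-p\mu'(J_{e'})$. Therefore
\[
|\nabla_e\nabla_{e'}\Phi(D)|\lesssim\big|\Cov_{\mu'}(\1_{J_e},\1_{J_{e'}})\big|+\mu'(J^*).
\]
On $J^*$, one of the two edges has an endpoint in $S_1$, the other has an endpoint in $S_2$, and the two remaining endpoints are connected off $S_1\cup S_2$. By (P2), $\mu'(J^*)\lesssim n^{-4}\tau(x,w)$. This is $o(n^{-8})$ when $\|x-w\|\ge\delta n$.

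The covariance is a sum of four terms, one for each way of orienting the two edges. Writing $e=\{x,x'\}$ and $e'=\{w,w'\}$, it is enough to bound
\[
\Gamma=\Cov_{\mu'}\big(\xi_1(x')\xi_2(x),\ \xi_1(w')\xi_2(w)\big).
\]
By (P2), \eqref{eq.cov} and~\eqref{eq.conv},
\[
|\Gamma|\lesssim\big(n^{-4}+n^{-2}\tau_2(x,w)\big)^2\lesssim n^{-8}+n^{-4}\tau(x,w),
\]
which proves the first assertion.

Assume now that $\|x-w\|\ge\delta n$. Let $a_y(S)$ be the probability that $y\con\gh_1$ in the graph with $D'$, $S$ and $\gh_2$ deleted. Set $\rho_x=a_{x'}(S_2)\xi_2(x)$ and $\rho_w=a_{w'}(S_2)\xi_2(w)$. Conditioning on $S_2$ gives
\[
\Gamma=\mu'\big[\xi_2(x)\xi_2(w)\,\Cov(\xi_1(x'),\xi_1(w')\mid S_2)\big]+\Cov_{\mu'}(\rho_x,\rho_w).
\]
By~\eqref{eq.cov} the first term is $O(n^{-4}\cdot n^{2-d})=o(n^{-8})$. Next, $a_{x'}\lesssim n^{-2}$, and by the BK inequality,
\[
0\le a_{x'}(S)-a_{x'}(S\cup z)\le\tau(x',z)\,b(z)\lesssim n^{-2}\tau(x,z).
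\]
Hence $Cn^{-2}R_x\pm\rho_x$ are increasing in $S_2$, for some constant $C$. Indeed, adding $x$ to $S_2$ increases $R_x$ by at least $1$, and adding $z\ne x$ increases it by $\xi_2(x)\tau(x,z)$. Now~\eqref{eq.newman} and Lemma~\ref{lem.R} give
\[
|\Cov_{\mu'}(\rho_x,\rho_w)|\lesssim n^{-4}\,\Cov_{\mu'}(R_x,R_w)=o(n^{-8}),
\]
as required.
\end{proof}

\section{The cost of deleting a cluster}\label{sec.cluster}

In this section we prove that $\Psi$ is asymptotically linear. Let $E(K)$ be the set of lattice edges with an endpoint in $K$. Once these are deleted, a site of $K$ can connect $\gh_1$ to $\gh_2$ only through its own two ghost edges. Together with~\eqref{eq.first}, this gives
\begin{equation}\label{eq.Psi}
\Psi(K)=\Phi(E(K))+O(n^{-8}|K|),\qquad0\le\Psi(K)\lesssim X_n^K(1),
\end{equation}
with constants independent of $M$. We identify a function $g_n$ on $\Z^d$ with the step function $x\mapsto g_n(\lfloor nx\rfloor)$ on $\R^d$. Define also
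\[
\cG_M=\big\{K\subset Q_M:\ n^4/M\le|K|\le Mn^4\big\}.
\]

\begin{proposition}\label{prop.linear}
Assume {\rm(H)}. There are deterministic and uniformly bounded functions $g_n$ on $\Z^d$ such that for every $M$,
\[
\lim_{n\to\infty}\ \sup_{o\in Q_M}n^2\,\E\Big[\big|\Psi(\cC(o))-X_n^{\cC(o)}(g_n)\big|\cdot\1(\cC(o)\in\cG_M)\Big]=0.
\]
\end{proposition}

Fix $o\in Q_M$, let $K=\cC(o)$, and let $T(y,z)=\P(y,z\in K)$. The tree graph inequality~\cite{AN} states that $T(y,z)\le\sum_s\tau(o,s)\tau(s,y)\tau(s,z)$. With~\eqref{eq.conv} it yields the following bounds, in which $y,z$ range over $Q_M$, $\delta\ge1/n$, and $\sum^\delta$ is restricted to pairs for which two of $o,y,z$ are within distance $\delta n$:
\begin{equation}\label{eq.three}
\sum_{y,z}T(y,z)\lesssim n^6,\qquad
\sideset{}{^\delta}\sum_{y,z}T(y,z)\lesssim\delta^2n^6,\qquad
\sum_{\|y-z\|_\infty>r}T(y,z)\tau(y,z)\lesssim n^2r^{6-d}.
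\end{equation}
For the last one, fix $s-y$ and $z-y$ and sum $\tau(o,s)$ over $y$. This gives a factor $n^2$, and leaves $\sum_{\|a\|_\infty>r}\tau_2(a)\tau(a)\lesssim r^{6-d}$.

We first prove a law of large numbers for local functions along $K$. Let $\nu_y$ be the translate of $\nu$ by $y$.

\begin{lemma}\label{lem.lln}
Fix $r\ge1$. For each $y$, let $\chi_y$ be a function of the edges inside $Q(y,r)$, possibly depending on $n$, with $|\chi_y|\le1$ and $\nu_y(\chi_y)=0$. Then, uniformly in $o\in Q_M$,
\[
\E\Big[\Big(\sum_{y\in K\cap Q_M}\chi_y\Big)^2\Big]=o(n^6).
\]
\end{lemma}

\begin{proof}[\bf Proof]
Let $k=\lfloor\log n\rfloor$. We expand the square. By~\eqref{eq.three} we may discard the pairs $(y,z)$ for which $o$ or $z$ is in $Q(y,2k)$. For any other pair, consider the clusters of the configuration restricted to $\Z^d\setminus Q(y,k)$. Let $K'$ be the one containing $o$, and let $W$ be the union of those which meet $\{o\}\cup Q(z,r)$. Let $V$ be the set of sites of $Q(y,k)$ joined to $K'$ by an open edge. Define
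\[
E'=\{z\in K'\}\cap\{y\con V\text{ off }W\},
\]
which is contained in $\{y,z\in K\}$.

Condition on $W$ and on the edges touching it. This determines $K'$, $V$ and $\chi_z$, while the other edges keep their law. Since $V\cup W$ does not meet $Q(y,k-L)$, Theorem~\ref{thm.iic} gives
\[
\big|\E[\chi_y\chi_z\1_{E'}]\big|\le o(1)\,\P(E')\le o(1)\,T(y,z).
\]
This is uniform in $y$ and $z$, because $Q(y,r)$ has a fixed finite number of configurations. By~\eqref{eq.three} the sum of these terms is $o(n^6)$.

Suppose now that $y,z\in K$ and $E'$ fails. If $z\notin K'$, then $\{o\con a\}\circ\{a\con z\}$ holds for some $a\in Q(y,k)$. If $z\in K'$, follow an open path from $y$ to $o$ until it first enters $W$. It does so from a site $a\in Q(y,k)$, and into a cluster other than $K'$. So $\{o\con z\}\circ\{a\con a'\}$ holds for some $a'\in Q(z,r)$. By the BK inequality and~\eqref{eq.conv}, the probabilities of these events, summed over $y$ and $z$, are $O(k^dr^dn^4)=o(n^6)$.
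\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop.linear}]
Order $\Z^d$ lexicographically. For a finite set $S\ni y$, let $S_{<y}$ and $S_{\le y}$ be the corresponding initial segments of $S$, and set
\[
\psi_y(S)=n^4\big(\Phi(E(S_{\le y}))-\Phi(E(S_{<y}))\big).
\]
By~\eqref{eq.first} these functions are bounded by a constant which depends only on the fields and the lattice. By telescoping, $\Phi(E(K))=n^{-4}\sum_{y\in K}\psi_y(K)$. We fix a large $r$ and modify this sum in three steps. By the error of a step we mean $n^2$ times the expected absolute change on the event $\{K\in\cG_M\}$.

First we replace $\psi_y(K)$ by $\psi_y(K\cap Q(y,r))$. As $r\ge L$, both are increments of $\Phi$ when the same edges at $y$ are added. The two sets to which they are added differ only by edges touching $K\setminus Q(y,r)$. So the difference is $n^4$ times a sum of second differences of $\Phi$, with a bounded number of terms for each $z\in K\setminus Q(y,r)$. We apply Proposition~\ref{prop.second} with a multiple of $M$, using its first bound when $\|y-z\|<\delta n$ and its second bound otherwise. By~\eqref{eq.three} the error is $\lesssim r^{6-d}+\delta^2+o(1)$. Since $\delta$ is arbitrary, it is $\lesssim r^{6-d}+o(1)$.

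Next let $K_y$ be the cluster of $y$ in the configuration restricted to $Q(y,r^d)$. We replace $\psi_y(K\cap Q(y,r))$ by the local function
\[
\tilde\psi_y=\psi_y(K_y\cap Q(y,r)).
\]
If $y\in K$ and the two arguments differ, then some $t\in K\cap Q(y,r)$ is not in $K_y$. There are then two vertex-disjoint open paths, starting from $y$ and from $t$, which both travel a distance $r^d/2$. Follow an open path from $o$ to $y$ until it meets one of them. This connects $o$ to one of $y,t$, disjointly from the path of the other. By the BK inequality and the one arm bound, the error of this step is
\[
\lesssim n^{-2}\sum_{y\in Q_M}\ \sum_{t\in Q(y,r)}\big(\tau(o,y)+\tau(o,t)\big)\,r^{-2d}\lesssim r^{-d}.
\]

Finally we replace $\tilde\psi_y$ by $\nu_y(\tilde\psi_y)$. Since $\P(K\in\cG_M)\lesssim n^{-2}$, Cauchy--Schwarz and Lemma~\ref{lem.lln} show that the error is $o(1)$.

The resulting sum is $X_n^K(g_n^r)$, with $g_n^r(y)=\vartheta\,\nu_y(\tilde\psi_y)$. This function depends neither on $M$ nor on $o$. By~\eqref{eq.Psi}, for each $M$ the total error tends to zero when $n\to\infty$ and then $r\to\infty$. We conclude by taking $g_n=g_n^{r_n}$, with $r_n\to\infty$ slowly enough.
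\end{proof}

\section{Disconnecting two ghost fields}\label{sec.ghost}

In this section we prove Theorem~\ref{thm.ghost}. We start with the density profiles.

\begin{proposition}\label{prop.profile}
Under {\rm(H)}, the convergence~\eqref{eq.profile} holds along the given sequence.
\end{proposition}

\begin{proof}[\bf Proof]
Because the solution of~\eqref{eq.soft} is unique, we may pass to a subsequence. We thus assume that $g_n$ converges to some $g$ in the weak-$*$ topology of $L^\infty(\R^d)$. Fix a non-empty $I\subseteq\{1,2\}$, and let $k_n=g_n-\vartheta n^4h_I$. Then $k_n$ converges weak-$*$ to $k=g-f_I$. Fix $x\in\R^d$, and write $o=\lfloor nx\rfloor$, $K=\cC(o)$, $X_n=X_n^K$ and $\ell_n=\Psi(K)-h_I(K)$.

We first claim that
\begin{equation}\label{eq.joint}
\alpha n^2\,\E\big[H(X_n(1),\ell_n)\big]\longrightarrow\N_x\big[H(X(1),X(k))\big],
\end{equation}
for every continuous $H$ which vanishes when its first argument is outside a compact subset of $(0,\infty)$. By~\eqref{eq.Psi}, $|\ell_n|\lesssim X_n(1)$, and also $|X(k)|\lesssim X(1)$. So we may assume that $H$ is bounded and uniformly continuous. The event on which $H$ does not vanish has probability $O(n^{-2})$. By the one arm bound, its intersection with $\{K\notin\cG_M\}$ has probability at most $C(Mn)^{-2}$ when $M$ is large, with $C$ independent of $M$. On $\{K\in\cG_M\}$, Proposition~\ref{prop.linear} allows us to replace $\ell_n$ by $X_n(k_n)$.

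Now consider the functions $n^{2d-6}\,T(\lfloor ny\rfloor,\lfloor nz\rfloor)$. They converge almost everywhere to some $T_\infty(y,z)$, by Theorem~\ref{thm.sbm}. They are bounded away from the diagonals by the tree graph inequality, and have small mass near the diagonals by~\eqref{eq.three}. So they converge in $L^1_{\rm loc}$. Hence, for any bounded continuous $\tilde k$,
\[
\limsup_{n\to\infty}n^2\,\E\big[X_n(k_n-\tilde k)^2\,\1(K\subset Q_M)\big]\le\vartheta^{-2}\iint_{([-M,M]^d)^2}T_\infty(y,z)\,(k-\tilde k)(y)\,(k-\tilde k)(z)\,dy\,dz.
\]
Let $\tilde k$ tend to $k$ boundedly and almost everywhere. Then the right hand side tends to zero. Also $X(\tilde k)\to X(k)$ holds $\N_x$-almost everywhere, since the mean of $X$ is absolutely continuous. For fixed $\tilde k$, Theorem~\ref{thm.sbm} applies to $H(X_n(1),X_n(\tilde k))$. This proves~\eqref{eq.joint}.

We next remove the cutoff on the mass. The volume tail of Theorem~\ref{thm.known} gives, for $\eps\le1$,
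\[
n^2\,\E\big[|1-e^{\ell_n}|\,\1(X_n(1)\le\eps)\big]\lesssim\sqrt\eps.
\]
For large masses we go back to the conditioned measure. Pick $i\in I$. By~\eqref{eq.cavity} and (P2), for $m\ge1$,
\[
\E\big[e^{\ell_n}\,\1(X_n(1)>m)\big]\le\mu\big(o\notin S_i,\ |\cC(o)|>m\vartheta n^4\big)\le\P\big(|\cC(o)|>m\vartheta n^4\big)\lesssim m^{-1/2}n^{-2}.
\]
By~\eqref{eq.joint} and monotone convergence, it follows that
\begin{equation}\label{eq.ui}
\sup_x\ \N_x\big[e^{X(k)}\,\1(X(1)>m)\big]\lesssim m^{-1/2}.
\end{equation}
Combining these bounds with~\eqref{eq.joint} and~\eqref{eq.cavity2}, we obtain for every $x$,
\[
\alpha n^2\mu(\lfloor nx\rfloor\in S_I)\longrightarrow U_I(x):=\N_x\big[1-e^{X(k)}\big].
\]
By (P2) and~\eqref{eq.b}, $0\le U_I(x)\lesssim\br x^{2-d}$. Moreover $U_I$ is continuous. Indeed, translations of $k$ are continuous in $L^1_{\rm loc}$, so $X(k(x+\cdot))$ is continuous in $x$, in $\N_0$-measure on each event $\{X(1)>\eps\}$, and~\eqref{eq.ui} controls the large masses.

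We cannot apply~\eqref{eq.laplace} to $U_I$ directly, as $-k$ may take negative values. Consider instead
\[
U^\lambda(x)=\N_x\big[1-e^{X(k)-\lambda X(1)}\big],\qquad\mathrm{Re}\,\lambda\ge0.
\]
By~\eqref{eq.ui} this is bounded uniformly in $x$ and locally uniformly in $\lambda$. It is continuous in $\lambda$, and holomorphic for $\mathrm{Re}\,\lambda>0$. For real $\lambda\ge\|k\|_\infty$, \eqref{eq.laplace} gives $-\Delta U^\lambda+\frac12(U^\lambda)^2=\lambda-k$. After pairing with a test function, this identity extends by analyticity to $\mathrm{Re}\,\lambda>0$, and by continuity to $\lambda=0$. Thus
\begin{equation}\label{eq.UI}
-\Delta U_I+\tfrac12U_I^2=f_I-g.
\end{equation}

Let $u=U_{\{1\}}$ and $v=U_{\{2\}}$. Since $S_1\cap S_2=\emptyset$ under $\mu$, we have $U_{\{1,2\}}=u+v$. Subtracting the equations~\eqref{eq.UI} for $I=\{1\}$ and $I=\{2\}$ from the one for $I=\{1,2\}$ gives $uv=g$. So $(u,v)$ solves~\eqref{eq.soft}. The decay of $u$ and $v$ shows that they belong to $\cP$, and the proof is complete.
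\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm.ghost}]
Existence and uniqueness are part of Lemma~\ref{lem.pde}. Assume first that $f_2\gtrsim\varphi$. Let $\mu^\theta$ and $(u_\theta,v_\theta)$ correspond to the fields $(f_1,\theta f_2)$. By (P1), the function $\theta\mapsto F_n(f_1,\theta f_2)$ is concave, vanishes at $0$, and has derivative
\begin{equation}\label{eq.deriv}
n^{-d}\sum_yf_2(y/n)\cdot\alpha n^2\mu^\theta(y\in S_1).
\end{equation}
This is bounded uniformly in $n$ and $\theta$, by (P2). So every sequence has a subsequence along which these functions converge to a concave Lipschitz function $F$.

For all but countably many $\theta>0$, the function $F$ is differentiable at $\theta$, and then~\eqref{eq.deriv} converges to $F'(\theta)$. For such $\theta$ the fields $(f_1,\theta f_2)$ satisfy (H). Proposition~\ref{prop.profile} and dominated convergence give $F'(\theta)=\int f_2u_\theta$. By Lemma~\ref{lem.pde} this is also the derivative of $\cE(f_1,\theta f_2)$, which vanishes at $\theta=0$. Hence $F(\theta)=\cE(f_1,\theta f_2)$ for all $\theta$.

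The limit does not depend on the subsequence, so $F_n(f_1,f_2)\to\cE(f_1,f_2)$. It is also differentiable at $1$. Therefore (H) holds along the full sequence, and so does~\eqref{eq.profile}. By symmetry the theorem also holds when $f_1\gtrsim\varphi$.

For general fields, note that $0\le F_n(f_1,f_2+\delta\varphi)-F_n(f_1,f_2)\lesssim\delta$, as in~\eqref{eq.deriv}. Moreover, increasing $h_2$ decreases $S_1$ stochastically, by (P1) and (P3), and hence increases $S_2$, by (P2). So the densities in~\eqref{eq.profile} lie between those for the fields $(f_1,f_2+\delta\varphi)$ and $(f_1+\delta\varphi,f_2)$. We conclude by letting $\delta\to0$ and using the continuity in Lemma~\ref{lem.pde}.
\end{proof}

\section{Disconnecting two sets}\label{sec.sets}

In this section we prove Theorems~\ref{thm.main} and~\ref{thm.var}. Fix disjoint regular sets $A$ and $B$. Constants may now depend on $A$ and $B$, but not on the fields. By the Lebesgue density theorem the boundary of a regular set has measure zero. So the indicators of $A$, $B$ and their neighbourhoods are fields. Let
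\[
\cE_\infty=\lim_{t\to\infty}\cE(t\1_A,t\1_B),
\]
which is an increasing limit by Lemma~\ref{lem.pde}. We first show that $\cE_\infty$ is the exponential rate, and then identify it with $\ccap(A,B)$.

\subsection{From ghost fields to sets}

The next lemma says that a ghost field of intensity much larger than $m^{-4}$, on a neighbourhood of width of order $m$, is at least as hard to avoid as the set itself, up to a small error. Write $\mathcal F(h_1,h_2)=-\log Z$, so that $\pcap(A_n,B_n)=\mathcal F(\infty\1_{A_n},\infty\1_{B_n})$.

\begin{lemma}\label{lem.pioneers}
There is $C=C(d,L)$ such that the following holds. Let $S\subset\Z^d$ be finite, let $m\ge2L$ be an integer, and let $S^+=\bigcup_{x\in S}Q(x,5m)$. Suppose that $h_1$ is finite and that $h_1\ge\Lambda m^{-4}$ on $S^+$, for some $\Lambda>0$. Suppose also that $h_2(y)=0$ and $\P(y\in S_2)\le1/2$ for all $y\in S^+$. Then
\[
\mathcal F(\infty\1_S,h_2)\le\Big(1+\frac C\Lambda\Big)\mathcal F(h_1,h_2).
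\]
\end{lemma}

\begin{proof}[\bf Proof]
We have $\P(S_2\cap S=\emptyset)\ge Z\cdot\mu(S_2\cap S=\emptyset)$, so we need a lower bound on the last factor. Let $\mathbf P$ be the conditional law given $S_1$ under $\mu$. By (P2), it is Bernoulli percolation on a subgraph. Let $\beta(y)=\mathbf P(y\in S_2)$, which is at most $1/2$ on $S^+$.

Let $z\in m\Z^d$ be such that $Q(z,m)$ meets $S$, and let $k\in[2m,3m]$ be an integer. In the subgraph, reveal the set $O$ of sites connected to $Q(z,m)$ inside $Q(z,k)$. Let $\Pi$ be the set of sites outside $Q(z,k)$ with a neighbour in $O$. An open path from $Q(z,m)$ to $\gh_2$ leaves $O$ for the last time by a step into $\Pi$. Hence, by the Harris inequality,
\[
\mathbf P\big(S_2\cap Q(z,m)=\emptyset\mid O\big)\ge\prod_{y\in\Pi}(1-\beta(y))\ge\exp\Big(-2\sum_{y\in\Pi}\beta(y)\Big).
\]
If $y\in\Pi$, then a neighbour of $y$ has an open path to distance $m/2$ inside a half-space, whose boundary is within distance $L$. Opening at most $L$ more edges extends this path to the boundary. So $\mathbf P(y\in\Pi)\lesssim m^{-3}$, by Theorem~\ref{thm.known}. Moreover $\Pi\subset Q(z,k+L)\setminus Q(z,k)$. Using Jensen's inequality and then averaging over $k$, we get
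\[
-\log\mathbf P\big(S_2\cap Q(z,m)=\emptyset\big)\lesssim m^{-4}\sum_{y\in Q(z,4m)}\beta(y).
\]
The cubes $Q(z,4m)$ lie in $S^+$ and have bounded overlap. We apply the Harris inequality over $z$, and Jensen's inequality over $S_1$, to obtain
\[
-\log\mu(S_2\cap S=\emptyset)\lesssim m^{-4}\sum_{y\in S^+}\mu(y\in S_2)\le\frac1\Lambda\,\mu[h_1(S_2)].
\]
By (P1), $\mu[h_1(S_2)]$ is the derivative at $1$ of the concave function $\theta\mapsto\mathcal F(\theta h_1,h_2)$, which vanishes at $0$. It is therefore at most $\mathcal F(h_1,h_2)$.
\end{proof}

We now show that such neighbourhoods can be added at a negligible cost. Let $\eps_1=\mathrm{dist}(A,B)/4$. We use the Keller--Osserman bound~\cite{Kel,Oss}: if $w\ge0$ and $\Delta w\ge\frac12w^2$ in a ball of radius $\rho$, then $w\le C\rho^{-2}$ at its centre, with $C=C(d)$.

\begin{lemma}\label{lem.fatten}
There is $\eps_0\in(0,\eps_1)$ such that the following holds for all large $t$. Let $f_1\ge t\1_A$ and $f_2$ be fields, with $f_2$ supported in $B^{\eps_1}$. Then the solution of~\eqref{eq.soft} satisfies
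\begin{equation}\label{eq.lower}
u\gtrsim\eps^{-2}\quad\text{on }A^\eps,\qquad\text{for all }\eps\in[t^{-1/4},\eps_0].
\end{equation}
Moreover, there is $\eps$ in this interval such that for all $\Lambda>0$,
\[
\cE\big(f_1+\Lambda\eps^{-4}\1_{A^\eps},f_2\big)\le\Big(1+\frac{C\Lambda}{\log t}\Big)\cE(f_1,f_2).
\]
\end{lemma}

\begin{proof}[\bf Proof]
The sum $s=u+v$ satisfies $-\Delta s+s^2\ge f_1$. Let $O$ be the ball of radius $c$ around the origin, where $c$ is the regularity constant of $A$, and let $\gamma=G\1_O$. As $G(\gamma^2)\lesssim\gamma$, the function $s_0=\delta\gamma-\delta^2G(\gamma^2)$ is positive for small $\delta>0$. It satisfies $-\Delta s_0+s_0^2\le\1_O$.

Let $x\in A^\eps$. There is a ball of radius $c\eps$ inside $A$, whose centre $z$ is within distance $2\eps$ of $x$. Since $t\ge\eps^{-4}$, the maximum principle gives
\[
s(x)\ge\eps^{-2}s_0\big((x-z)/\eps\big)\gtrsim\eps^{-2}.
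\]
By the Keller--Osserman bound, $v\lesssim1$ on $A^{\eps_1}$. This proves~\eqref{eq.lower}, if $\eps_0$ is small enough.

Now sum over dyadic $\eps\in[t^{-1/4},\eps_0]$. By~\eqref{eq.lower}, $\sum_\eps\eps^{-4}\1_{A^\eps}\lesssim u^2$. So by~\eqref{eq.energy},
\[
\sum_\eps\eps^{-4}\int_{A^\eps}v\lesssim\int u^2v\le2\,\cE(f_1,f_2).
\]
Hence one of the terms is $\lesssim\cE(f_1,f_2)/\log t$. Finally, $\cE$ is concave in $f_1$, by (P1) and Theorem~\ref{thm.ghost}. So Lemma~\ref{lem.pde} gives $\cE(f_1+f,f_2)\le\cE(f_1,f_2)+\int fv$ for every field $f$, and the second assertion follows.
\end{proof}

\begin{proposition}\label{prop.rate}
One has $0<\cE_\infty<\infty$, and $\pcap(A_n,B_n)\sim\kappa\,\cE_\infty\,n^{d-6}$.
\end{proposition}

\begin{proof}[\bf Proof]
Let $q_n=\pcap(A_n,B_n)/(\kappa n^{d-6})$. For the fields $(t\1_A,t\1_B)$, the event $A_n\ncon B_n$ implies $\gh_1\ncon\gh_2$. So $\liminf q_n\ge\cE_\infty$, by Theorem~\ref{thm.ghost}. For these fields $v>0$ by the strong maximum principle, so $\cE_\infty>0$ by~\eqref{eq.energy}.

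Fix $\Lambda\ge1$ and a large $t$. Starting from $(t\1_A,t\1_B)$, apply Lemma~\ref{lem.fatten} to the first field and then to the second. We obtain $\eps,\eps'>0$, and fields $f_1\ge\Lambda\eps^{-4}\1_{A^\eps}$ and $f_2\ge\Lambda\eps'^{-4}\1_{B^{\eps'}}$, supported in $A^{\eps_1}$ and $B^{\eps_1}$, such that
\[
\cE(f_1,f_2)\le\Big(1+\frac{C\Lambda}{\log t}\Big)^2\cE(t\1_A,t\1_B).
\]
Now apply Lemma~\ref{lem.pioneers} with $S=A_n$ and $m=\lfloor\eps n/(5\sqrt d)\rfloor$. Then apply it again, with the indices exchanged, to $B_n$ and $\eps'$. Its last hypothesis holds for large $n$ by the one arm bound. With Theorem~\ref{thm.ghost}, this gives
\[
\limsup_{n\to\infty}q_n\le\Big(1+\frac C\Lambda\Big)^2\Big(1+\frac{C\Lambda}{\log t}\Big)^2\cE(t\1_A,t\1_B).
\]
The right hand side is finite, so $\cE_\infty<\infty$. Letting $t\to\infty$ and then $\Lambda\to\infty$ gives $\limsup q_n\le\cE_\infty$.
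\end{proof}

\subsection{Proofs of Theorems~\ref{thm.main} and~\ref{thm.var}}

It remains to study the blow-up problem. Let $(u,v)$ be any non-negative solution of~\eqref{eq.hard}--\eqref{eq.bc}. By the Keller--Osserman bound, $u\lesssim d_A^{-2}$ near $A$. Thus near $A$ each of $u$ and $v$ solves a linear equation $\Delta w=qw$, with $0\le q\lesssim d_A^{-2}$. Harnack's inequality and interior gradient estimates then give
\begin{equation}\label{eq.grad}
u\asymp d_A^{-2},\qquad|\nabla u|\lesssim u/d_A,\qquad|\nabla v|\lesssim v/d_A\qquad\text{near }A.
\end{equation}

\begin{lemma}\label{lem.unique}
The problem~\eqref{eq.hard}--\eqref{eq.bc} has at most one non-negative solution.
\end{lemma}

\begin{proof}[\bf Proof]
Let $(u,v)$ and $(u',v')$ be two solutions, and let $(\bar u,\bar v)$ be their average. Set $\delta_u=|u-u'|$ and $\delta_v=|v-v'|$. We have $\Delta(u-u')=(\bar u+\bar v)(u-u')+\bar u(v-v')$, and similarly for $v-v'$. So by Kato's inequality,
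\[
\Delta\delta_u\ge(\bar u+\bar v)\delta_u-\bar u\,\delta_v,\qquad\Delta\delta_v\ge(\bar u+\bar v)\delta_v-\bar v\,\delta_u.
\]
Adding these shows that $\delta_u+\delta_v$ is subharmonic in $\Omega$. By the maximum principle, \eqref{eq.bc} and symmetry, it is enough to prove that $\delta_u\to0$ at $A$.

Let $\eps>0$, and choose $\rho$ so small that $\delta_v\le\eps$ on $O=\{0<d_A<\rho\}$. Then $(\Delta-\bar u)(\delta_u-\eps)\ge0$ on $O$. By~\eqref{eq.grad}, after decreasing $\rho$ if needed, we have on $O$
\[
0\le\Delta\bar u=\bar u^2-\tfrac12uu'+O(\bar u)\le(1-c)\bar u^2\qquad\text{and}\qquad|\nabla\bar u|^2\lesssim\bar u^3,
\]
for some $c>0$. It follows that for small $\eta>0$, both $w=\bar u^{1+\eta}$ and $w=\bar u^{-\eta}$ satisfy $(\Delta-\bar u)w\le0$ on $O$. Choose $C$ such that $\delta_u\le C\bar u^{-\eta}$ on $\{d_A=\rho\}$. Since $\delta_u\le2\bar u$, and $\bar u\to\infty$ at $A$, the maximum principle gives
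\[
\delta_u-\eps\le\lambda\bar u^{1+\eta}+C\bar u^{-\eta}\qquad\text{on }O,
\]
for every $\lambda>0$. Letting $\lambda\to0$, we get $\limsup_{x\to A}\delta_u\le\eps$, as needed.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm.main}]
By Proposition~\ref{prop.rate}, Lemma~\ref{lem.unique} and symmetry, it suffices to construct a solution with $\frac12\int_\Omega u^2v=\cE_\infty$.

Let $(u_t,v_t)$ solve~\eqref{eq.soft} for the fields $(t\1_A,t\1_B)$. By the Keller--Osserman bound, $u_t\lesssim d_A^{-2}$ and $v_t\lesssim d_B^{-2}$. Both are subharmonic in $\Omega$ and vanish at infinity, so they are $\lesssim\br x^{2-d}$ outside a fixed ball. By elliptic regularity, a subsequence converges in $C^1_{\rm loc}(\Omega)$ to a solution $(u,v)$ of~\eqref{eq.hard}. By~\eqref{eq.energy},
\begin{equation}\label{eq.apriori}
t\int_Av_t+\frac12\int u_t^2v_t=t\int_Bu_t+\frac12\int u_tv_t^2=\cE(t\1_A,t\1_B)\le\cE_\infty.
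\end{equation}

We check~\eqref{eq.bc} at $A$, the case of $B$ being symmetric. The lower bound on $u$ follows from~\eqref{eq.lower}. In $A^{\eps_1}$ the functions $v_t$ are subharmonic and uniformly bounded, and $\int_Av_t\to0$. Let $\omega(\rho)$ be the supremum of $v$ on $A^\rho\setminus A$. For $x\in A^\rho\setminus A$, a fixed fraction of the ball of radius $2\rho$ around $x$ lies in $A$. Passing to the limit in the mean value inequality gives $\omega(\rho)\le(1-c)\,\omega(3\rho)$ for small $\rho$. So $v\to0$ at $A$.

Let $\zeta$ be smooth and compactly supported, equal to $1$ near $A$ and to $0$ near $B$. The equations~\eqref{eq.soft} give
\begin{equation}\label{eq.div}
\mathrm{div}(v_t\nabla u_t-u_t\nabla v_t)=\tfrac12u_tv_t^2-\tfrac12u_t^2v_t-t\1_Av_t+t\1_Bu_t.
\end{equation}
Testing against $\zeta$ and using~\eqref{eq.apriori}, we find
\[
\cE(t\1_A,t\1_B)=\int\Big(\tfrac12\zeta u_tv_t^2+\tfrac12(1-\zeta)u_t^2v_t+\nabla\zeta\cdot(v_t\nabla u_t-u_t\nabla v_t)\Big).
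\]
No mass concentrates near $A$ in this integral. Indeed, by Cauchy--Schwarz and~\eqref{eq.apriori},
\[
\int_{A^\rho}u_tv_t^2\le\Big(\int u_t^2v_t\Big)^{1/2}\Big(\int_{A^\rho}v_t^3\Big)^{1/2}\lesssim\big(t^{-1}+|A^\rho\setminus A|\big)^{1/2}.
\]
The same holds for $u_t^2v_t$ near $B$. We can therefore pass to the limit, and obtain
\begin{equation}\label{eq.flux}
\cE_\infty=\int_\Omega\Big(\tfrac12\zeta uv^2+\tfrac12(1-\zeta)u^2v+\nabla\zeta\cdot(v\nabla u-u\nabla v)\Big).
\end{equation}

By Fatou's lemma, $\int_\Omega u^2v<\infty$. Let $\zeta_\rho$ be a $(1/\rho)$-Lipschitz function equal to $1$ on $A^\rho$ and to $0$ outside $A^{2\rho}$. By~\eqref{eq.grad},
\[
\int_\Omega\big|\nabla\zeta_\rho\cdot(v\nabla u-u\nabla v)\big|\lesssim\rho^{-4}\int_{A^{2\rho}\setminus A^\rho}v\lesssim\int_{A^{2\rho}\setminus A}u^2v\longrightarrow0,\qquad\text{as }\rho\to0.
\]
In $\Omega$ the pair $(u,v)$ satisfies~\eqref{eq.div} without its last two terms. Testing this identity against $\zeta-\zeta_\rho$ and letting $\rho\to0$ gives
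\[
\int_\Omega\nabla\zeta\cdot(v\nabla u-u\nabla v)=\frac12\int_\Omega\zeta\,(u^2v-uv^2).
\]
Inserting this in~\eqref{eq.flux} yields $\cE_\infty=\frac12\int_\Omega u^2v$, and concludes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm.var}]
We have just shown that $\ccap(A,B)=\cE_\infty$. The pairs $(u_t,v_t)$ are admissible, so the supremum is at least $\cE_\infty$. Conversely, any admissible pair solves~\eqref{eq.soft} with bounded right hand sides, which are non-positive outside $A$ and $B$ respectively. For $t$ large these are at most $t\1_A$ and $t\1_B$. By the last item of Lemma~\ref{lem.pde}, the value of the pair is at most $\cE(t\1_A,t\1_B)\le\cE_\infty$.
\end{proof}

\end{document}
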